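\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[T1]{fontenc}
\usepackage[scale={0.78,0.78}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{earlier}{Theorem}
\renewcommand{\theearlier}{\Alph{earlier}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\BB}{\mathbb B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\sA}{\mathsf A}
\newcommand{\sU}{\mathsf U}
\newcommand{\dd}{\mathrm d}
\newcommand{\hb}{\hat\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\bp}{\mathbf p}
\newcommand{\sg}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
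\DeclareMathOperator{\dv}{div}

\title[Two-dimensional KPZ with a general nonlinearity]{The weak coupling limit of the two-dimensional KPZ equation with a general nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Collision local times of planar random walks are asymptotically independent and exponential. Through the Cole--Hopf transform, the Laplace transform $1/(1-\beta)$ of this law governs the isotropic KPZ equation in two dimensions. We treat equations that have neither this transform nor a known invariant measure, namely $\partial_tu=\frac12\Delta u+f(\nabla u)+\hb\sqrt{4\pi/\log N}\,\xi$ with $f$ even, analytic near $0$, and of arbitrary Hessian $Q$. For $\hb$ below a constant independent of $N$, we prove a pointwise Gaussian limit and an Edwards--Wilkinson limit at times of order $N$. The limiting diffusion matrix $D$ and noise strength $a$ solve the renormalisation group equations predicted by Wolf in 1991. In particular $a/(\det D)^{3/2}=\hb^2/(1-\hb^2\det Q)$, so the Erd\H{o}s--Taylor factor persists for every nonlinearity.
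\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Take $h$ independent simple random walks on $\mathbb Z^2$ started at the origin, and let $\mathsf L_N^{(i,j)}$ count the times $n\le N$ at which walks $i$ and $j$ meet. Erd\H{o}s and Taylor \cite{ET60} found the limit law of one such variable. The joint law is due to Lygkonis and Zygouras.

\begin{earlier}[\cite{LZ24}]\label{thmA}
If $|\beta_{i,j}|<1$ for all $i<j$, then
\[
\mathrm E\exp\Big(\frac{\pi}{\log N}\sum_{i<j}\beta_{i,j}\mathsf L_N^{(i,j)}\Big)\xrightarrow[N\to\infty]{}\prod_{i<j}\frac1{1-\beta_{i,j}} .
\]
\end{earlier}

For equal positive parameters, the left side is a moment of the partition function of the directed polymer, whose logarithm models a growing surface. The surfaces studied here solve
\begin{equation}\label{kpz}
\partial_tu=\tfrac12\Delta u+f(\nabla u)+\delta\xi,\qquad u(0,\cdot)=0,\qquad \delta:=\hb\sqrt{\frac{4\pi}{\log N}} .
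\end{equation}
The noise $\xi$ is space-time white noise convolved in space with an even function $\rho\in C_c^\infty(\R^2)$ of integral one. For a positive definite matrix $D$ and $a>0$, write $H^{D,a}$ for the solution on $\R^2$ of the Edwards--Wilkinson equation
\[
\partial_tH=\tfrac12D:\nabla^2H+\sqrt a\,\dot W,\qquad H(0,\cdot)=0,
\]
where $\dot W$ is space-time white noise. The isotropic case of \eqref{kpz} is well understood.

\begin{earlier}[\cite{CSZ17,CD20,G20,CSZ20}]\label{thmB}
Let $f(v)=\frac12|v|^2$ and $\hb<1$. After centring, $u(N,0)$ converges in law to a Gaussian variable of variance $\log\frac1{1-\hb^2}$. After centring and multiplication by $\sqrt{\log N/4\pi}$, the field $u(Nt,\sqrt Nx)$ converges to $H^{I,a}$ with $a=\hb^2/(1-\hb^2)$.
\end{earlier}

The factor $1/(1-\hb^2)$ is the one in Theorem \ref{thmA}. It appears because $e^u$ solves a linear equation, whose moments are exponential moments of collision times. This raises the question of whether the picture belongs to two-dimensional growth in general, or only to the one nonlinearity that can be linearised.

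Wolf \cite{W91} predicted an answer by a one-loop computation. Let $Q=\nabla^2f(0)$. In our normalisation, he predicted that $Q$ is not renormalised, and that the effective coefficients at time $N^s$ solve
\begin{equation}\label{wolf}
D'=\frac{a\,\big(2QD^{-1}Q-Q\tr(D^{-1}Q)\big)}{4\sqrt{\det D}},\qquad
a'=\frac{a^2\big((\tr D^{-1}Q)^2+2\tr (D^{-1}Q)^2\big)}{8\sqrt{\det D}},
\end{equation}
with $D(0)=I$ and $a(0)=\hb^2$. We prove this for small $\hb$. We pose \eqref{kpz} on the torus of side $N$, which is much larger than the diffusive length $\sqrt N$.

\begin{theorem}\label{main}
Let $f\colon\R^2\to\R$ be smooth, even and analytic near $0$, with $f(0)=0$. There is $\beta_0=\beta_0(f,\rho)>0$ such that the following holds for $0<\hb<\beta_0$. For each $T<\infty$, with probability tending to one, the solution of \eqref{kpz} exists up to time $TN$. Moreover, there are deterministic functions $c_N$ such that, with $(D,a)$ the solution of \eqref{wolf},
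\begin{equation}\label{point}
u(N,0)-c_N(N)\xrightarrow[N\to\infty]{(d)}\mathrm N\Big(0,\int_0^1\frac{a(s)\,\dd s}{\sqrt{\det D(s)}}\Big),
\end{equation}
and, jointly for finitely many $t>0$ and $\varphi\in C_c^\infty(\R^2)$,
\begin{equation}\label{field}
\sqrt{\frac{\log N}{4\pi}}\int\big(u(Nt,\sqrt Nx)-c_N(Nt)\big)\varphi(x)\,\dd x\xrightarrow[N\to\infty]{(d)}\int H^{D(1),a(1)}(t,x)\varphi(x)\,\dd x .
\end{equation}
\end{theorem}

The limits depend on $f$ only through $Q$. Differentiation shows that $g=a\det Q/(\det D)^{3/2}$ solves $g'=g^2$, and more precisely
\begin{equation}\label{ET}
\frac{a(s)}{(\det D(s))^{3/2}}=\frac{\hb^2}{1-s\hb^2\det Q}.
\end{equation}
Thus the Laplace transform of the exponential law appears for every $f$, at a parameter $\hb^2\det Q$ that may have either sign. For $Q=I$ we recover the constants of Theorem \ref{thmB}. For $Q=\mathrm{diag}(1,-1)$ we get $D=\sqrt{1+s\hb^2}\,I$. If $Q$ has eigenvalues $q_1>q_2>0$, the diffusivity increases in the first eigendirection and \emph{decreases} in the second.

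Formula \eqref{ET} suggests that the theorem holds whenever $\hb^2\det Q<1$. We do not prove this. Our argument needs the effective noise to be small in all of the $N^{O(1)}$ space-time cells at once, and this requires $\hb<\beta_0$.

The intuition for \eqref{wolf} is separation of scales, as for Theorem \ref{thmA}. Each scale changes the coefficients by a relative amount of order $1/\log N$, and there are of order $\log N$ scales. Distant scales interact only through these coefficients, so the changes add up to a differential equation.

Apart from the isotropic case, the only case we know to have been settled is that of a traceless quadratic form. There a suitable Fourier regularisation has a Gaussian invariant measure. Cannizzaro, Erhard and Toninelli \cite{CET23}, following \cite{CES21}, proved the Edwards--Wilkinson limit for that stationary equation for every $\hb$, with the diffusivity found above. The work \cite{CGT24} on the Burgers equation also uses an invariant measure. Other weak coupling results at the critical dimension concern semilinear heat equations \cite{DG22}, random initial data \cite{GRZ25}, and the linear Anderson model in four dimensions \cite{GR26,DS26}. To our knowledge, no weak coupling limit was known for a nonlinearity such as $f(v)=v_1^2+2v_2^2$ or $f(v)=v_1^2$. In one dimension, the independence of the limit from the details of $f$ is due to Hairer and Quastel \cite{HQ18}.

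Our approach is to remove scales one at a time and follow the resulting \emph{effective force}. For subcritical equations this idea is due to Kupiainen \cite{K16} and Duch \cite{D25}. See also \cite{BK91} for walks in random environments and \cite{MU18} for KPZ in dimensions $d\ge3$. We measure dependence by resampling the noise, in the spirit of \cite{Wu05}. The difficulty at the critical dimension is that the noise does not contract, so one cannot afford to lose a constant factor at each step. We bound its high moments by its variance, through a central limit estimate that spans many steps. We then control the variance exactly, using the invariance of the nonlinear terms under the addition of a constant to the noise.

\medskip
{\bf Relations to random polymers.}
The polymer has been studied in much finer detail. There are results on a growing number of replicas \cite{CN25,L26}, on the maximum \cite{CNZ25}, and on the critical point $\hb=1$ \cite{CSZ23,B+26}. All of them use the linear equation for $e^u$. Theorem \ref{main} shows that the Gaussian limits underlying this theory do not depend on that equation.

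\medskip
{\bf Outline.}
Section \ref{s2} defines one renormalisation step and collects estimates for it. Section \ref{s3} iterates the step, derives \eqref{wolf} and proves the theorem.

We write $L=\log N$. Parameters are chosen in this order: a large scale ratio $\ell$, a small $\eps$, a large $M$, a small $\hb$, and a large $N$. Constants $C_0$ depend on none of them, while constants $C$ may depend on $\ell$ and $\rho$. From Section \ref{s:sep} on, constants may depend on everything except $N$.

\section{Effective forces and auxiliary results}\label{s2}

Replacing $u$ by $u/r$ replaces $f$ by $f(r\,\cdot)/r$ and $\hb$ by $\hb/r$, and leaves Theorem \ref{main} unchanged. We may therefore assume that $f$ is holomorphic and bounded by $\eps^2$ on $\{v\in\mathbb C^2:|v|<4\}$.

Points of $\R^3$ are written $z=(t,x)$. The norm $|z|$ is Euclidean, but dilations are parabolic: $\Lambda z:=(\Lambda^2t,\Lambda x)$. The operators $\nabla$ and $\dv$ act on $x$. Functions on the torus are viewed as periodic functions. A \emph{test function} is a smooth function with compact support in time whose derivatives decay faster than any exponential.

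\subsection{Functional analytic framework}
A \emph{field} is a continuous function on $\R^3$ with values in a Banach space. Put
\[
|X|_{z,a}:=\sup_ye^{-a|y-z|}\|X(y)\|,\qquad |X|_z:=|X|_{z,1/10}.
\]
Let $\BB$ be the space of holomorphic functions $B$ on the open unit ball of $C_b(\R^3;\mathbb C^2)$ for which
\[
\|B\|:=|B[0]|+\sup_{v,h}\frac{|\dd B[v]h|}{|h|_{0,1}}<\infty .
\]
A \emph{force} is a $\BB$-valued field $F=(F_z)$. It acts on vector fields by $F[v](z):=F_z[v(z+\cdot)]$. Scalar fields are regarded as forces that do not depend on $v$. All our forces are real for real $v$. For random forces, expectations are taken at fixed $v$. The supremum above may be restricted to a countable set, so norms are measurable.

Suppose that $\Phi$ is a holomorphic function on a ball of radius $r$ in a space of bounded fields, with $|\dd\Phi[X]H|\le c|H|_{z,1}$. Then for $\|X\|_\infty\le r/2$ and $m\le5$,
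\begin{equation}\label{multi}
|\dd^m\Phi[X](H_1,\dots,H_m)|\le C_r\,c\prod_{i=1}^m|H_i|_z .
\end{equation}
To see this, cut each $H_i$ into pieces supported in shells of bounded width around $z$. If the outermost of $m$ pieces is at distance $j$, apply the hypothesis to it and Cauchy's estimate to the others. This gives a factor $e^{-j}e^{mj/10}$, and there are $O(j^m)$ such terms.

In particular, derivatives extend to fields of polynomial growth. For $B\in\BB$, a constant vector $e$ and a matrix $P$, we may thus define
\[
\pi_0B=B[0],\quad \pi_1B\cdot e=\dd B[0]e,\quad \pi_2B:P=\dd B[0](x\mapsto Px),\quad \pi_3B(e,e)=\dd^2B[0](e,e).
\]
We write $\pi=(\pi_2,\pi_3)$.

\subsection{One renormalisation step}
Let $G$ be the heat kernel of $\partial_t-\frac12\Delta$, extended by zero to $t\le0$. Fix a smooth probability density $\tau$ supported in $[1,2]$. Set $\theta(z)=\tau(t)G(z)$ and $\theta_\Lambda=\Lambda^{-4}\theta(\cdot/\Lambda)$, and define
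\[
\sA g(z):=\ell^2(\theta_\ell*g)(\ell z),\qquad \sU v(z):=\ell^{-1}(\theta*v)(z/\ell),\qquad \Gamma:=G-G*\theta_\ell*\theta_\ell .
\]
By the semigroup property, $\Gamma$ is $G$ times a bounded function of $t$ that vanishes for $t\ge4\ell^2$. For a small force $F$ and $\|v\|_\infty<1$, let $\zeta$ solve
\begin{equation}\label{zeta}
\zeta=\nabla\Gamma*F[\sU v+\zeta],
\end{equation}
and put
\[
(\cR F)[v]:=\sA\,F[\sU v+\zeta],\qquad (\cL F)[v]:=\sA\,F[\sU v],\qquad \cN(F):=\cR F-\cL F .
\]
If $v=\nabla G*(\cR F)[v]$, then $v'=\sU v+\zeta$ solves $v'=\nabla G*F[v']$. So $\cR F$ describes the same equation as $F$, on a scale $\ell$ times larger.

\begin{lemma}\label{l:L}
There are test functions $b_1,b_2,b_3$ with values in finite products of copies of $\BB$, independent of $\ell$, such that
\[
(\cL F)_z=\sA\pi_0F(z)+\int\big(\ell\, b_1(z-y)\pi_1F_{\ell y}+b_2(z-y)\pi_2F_{\ell y}+b_3(z-y)\pi_3F_{\ell y}\big)\dd y+(\mathcal EF)_z ,
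\]
where $\mathcal E$ is linear and $\|(\mathcal EF)_z\|\le C_0\ell^{-1}\int e^{-|z-y|}\|F_{\ell y}\|\dd y$. In particular,
\begin{equation}\label{crude}
\|(\cL F)_z\|\le C_0\ell^2\int e^{-|z-y|}\|F_{\ell y}\|\,\dd y .
\end{equation}
\end{lemma}
\begin{proof}
Let $V=\theta*v$ and $H=\theta*h$. Seen from the point $\ell y$, the fields $\sU v$ and $\sU h$ are $\phi(w)=\ell^{-1}V(y+w/\ell)$ and $\chi(w)=\ell^{-1}H(y+w/\ell)$. The derivatives of $V$ up to order two are bounded by $C_0$. Those of $H$ at $y+w/\ell$ are bounded by $C_0e^{|w|/\ell}|h|_{y,1}$. Taylor's formula and \eqref{multi} give, for $B\in\BB$,
\[
\dd B[\phi]\chi=\ell^{-1}\pi_1B\cdot H(y)+\ell^{-2}\pi_2B:\nabla H(y)+\ell^{-2}\pi_3B(V(y),H(y))+O\big(\ell^{-3}\|B\|\,|h|_{y,1}\big).
\]
The explicit terms are the derivative in $v$ of $\ell^{-1}\pi_1B\cdot V+\ell^{-2}(\pi_2B:\nabla V+\frac12\pi_3B(V,V))$ at $y$. Take $B=F_{\ell y}$, multiply by $\ell^2\theta(z-y)$ and integrate.
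\end{proof}

\begin{lemma}\label{l:N}
There is $\eps_1(\ell)>0$ such that $\cN$ is holomorphic on $\{\|F\|_\infty<\eps_1\}$, and
\begin{equation}\label{N}
\big\|\dd^m\cN(F)(H_1,\dots,H_m)_z\big\|\le C\|F\|_\infty^{(2-m)_+}\prod_{i=1}^m|H_i|_{\ell z},\qquad 0\le m\le4 .
\end{equation}
Moreover, $\cN(F+c)=\cN(F)$ if $c$ is a scalar function of time.
\end{lemma}
\begin{proof}
Write $\phi$ in place of $\sU v$. For $\|\phi\|_\infty<\frac12$ and small $F$, equation \eqref{zeta} is a contraction, so $\zeta$ is holomorphic in $(F,\phi)$. Differentiating in a direction $(H,\chi)$ gives
\[
|\dd\zeta|_{z,1}\le C|H|_{z,1}+C\|F\|_\infty\big(|\chi|_{z,1}+|\dd\zeta|_{z,1}\big),
\]
and the last term can be absorbed. Hence \eqref{multi} applies to $(F,\phi)\mapsto(F[\phi+\zeta]-F[\phi])(z)$, which vanishes to second order at $F=0$. Use one of the five directions for the derivative in $v$, note that $|\sU h|_{\ell y}\le C|h|_{y,1}$, and apply $\sA$. The last claim holds because $\nabla\Gamma*c=0$.
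\end{proof}

Call a force \emph{neutral} if it is deterministic, invariant under spatial translations, and has $\pi_0=\pi_1=0$.

\begin{lemma}\label{l:neutral}
Let $B,B'$ be neutral with norms at most $\eps$. Then $\cR B$ is neutral, and $\pi\cR B$ is a convex average in time of $\pi B$. Moreover,
\[
\|\cR B-\cR B'\|_\infty\le C_0\|\pi(B-B')\|_\infty+\tfrac12\|B-B'\|_\infty .
\]
\end{lemma}
\begin{proof}
If $v$ is constant, then $B[\sU v]$ depends only on time, so $\zeta=0$. If $v=Px$, then $\dd B[0]\sU v=\ell^{-2}\pi_2B:P$ depends only on time, so $\dd\zeta=0$. Thus $\pi_i\cN(B)=0$ for $i\le3$, and the first two claims follow by evaluating $\cL B$ on these fields. The inequality follows from Lemmas \ref{l:L} and \ref{l:N} once $C_0\ell^{-1}+C\eps\le\frac12$.
\end{proof}

\subsection{Averaging of weakly dependent fields}
Our random fields are functions of the underlying white noise. A field at \emph{level} $k$ is written in coordinates dilated by $\ell^k$, and so $\sA,\cL,\cN$ raise the level by one. We only use levels at which the period is at least $N^{1/3}$.

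Let $X^{z,R}$ be $X$ evaluated after the noise outside the ball $B(z,R)$ has been resampled. For even integers $p,q\ge2$, define
\[
[X]_p:=\sup_{z,\,R\ge0}(1+R)^{20}\Big\|\sup_{|y-z|\le1}\|X(y)-X^{z,R}(y)\|\Big\|_{L^p},\qquad \sg X_p:=\max_{q\le p}\frac{[X]_q}{\sqrt q}.
\]
The case $R=0$ controls $X-\E X$. We record two elementary facts.

First, $X$ and $X^{z,R}$ use the same noise in $B(y,R-|y-z|)$. Summing over unit cubes gives $\||X-X^{z,R}|_z\|_{L^p}\le C_0(1+R)^{-20}[X]_p$. Hence pointwise Lipschitz bounds, such as those in Lemmas \ref{l:L} and \ref{l:N}, give bounds on $[\,\cdot\,]_p$ with constants independent of $p$. By H\"older's inequality, an $m$-linear map as in \eqref{N} sends centred fields $H_i$ to a field with $[\,\cdot\,]_p\le C\prod[H_i]_{mp}$.

Second, a joint cumulant of order at most four of scalar fields $X_i$, at points of diameter $R$, is at most $C(1+R)^{-20}\prod[X_i]_4$. Indeed, the points split into two groups at distance at least $R/3$. Such cumulants are therefore integrable in all but one of the points. For jointly stationary scalar fields, put
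\[
(X|X'):=\int\Cov(X(0),X'(z))\,\dd z,
\]
with the integral taken over all times and one spatial period. This form is nonnegative and at most $C[X]_2[X']_2$. It is preserved by $\sA$, and it vanishes if one argument is the divergence of a stationary field.

\begin{lemma}\label{l:avg}
Let $X$ be a centred scalar field and $b$ a Banach space valued test function. For $\Lambda\ge1$, let $Y(z)=\Lambda^2\int b(z-y)X(\Lambda y)\dd y$. The following hold with constants independent of $p$ and $\Lambda$.
\begin{enumerate}
\item[(a)] $\sg Y_p\le C_b\sg X_p$.
\item[(b)] If $[X]_q\le sq$ for all $q\le p$, then $\sg Y_p\le C_bs(1+\sqrt p/\Lambda)$.
\item[(c)] Let $p\ge4$ and $[X]_p\le1$. Let $X^\circ$ be stationary and centred, with $[X^\circ]_p\le1$, and put $\sigma^2=(X^\circ|X^\circ)$. Let $\mathcal D$ be $\R^3$ or $\{t>0\}$, and assume $\|X(z)-X^\circ(z)1_{\mathcal D}(z)\|_{L^2}\le C(1+|t|)^{-4}$. Then $\sg Y_p\le C_b(\sigma+p\Lambda^{-1/4})$. If $b$ is real, $\sigma\Lambda^{1/4}\to\infty$ and the period of $Y$ tends to infinity, then $Y(z)/\sigma$ is asymptotically normal, with variance $\int_{\mathcal D}b(z-y)^2\dd y+o(1)$.
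\end{enumerate}
\end{lemma}
\begin{proof}
Write $X=\sum_rX_r$ over $r=1,2,4,\dots$, where $X_r(y)$ is the increment of the conditional expectations of $X(y)$ given the noise in $B(y,r)$. Then $\|X_r(y)\|_{L^q}\le C_0r^{-20}[X]_q$. Tile space-time by cubes of side comparable to $r$. They fall into boundedly many classes within which the integrals $\int_{\rm cube}\varphi X_r$ are independent. After symmetrisation, compare even moments with those of Gaussian variables, or of two-sided exponential variables. Summing over $r$ gives
\begin{equation}\label{sum}
\Big\|\int\varphi X\Big\|_{L^p}\le C_0\sqrt p\,\sg X_p\|\varphi\|_{L^2},\qquad
\Big\|\int\varphi X\Big\|_{L^p}\le C_0s\big(\sqrt p\,\|\varphi\|_{L^2}+p\|\varphi\|_\infty\big),
\end{equation}
the second under the hypothesis of (b).

The kernel $J(z)=e^{-|z|}/8\pi$ inverts $(1-\Delta_{\R^3})^2$, so $b=J*b'$ for another test function $b'$. It therefore suffices to bound pointwise values of $Y$ when $b=J$. For this take $\varphi=\Lambda^{-2}J(z-\cdot/\Lambda)$ in \eqref{sum}. Resampling outside $B(z,R)$ affects only the terms with $|y-z|>R/2$, where $J$ is exponentially small, and those with $r>\Lambda R/2$. For the latter, Minkowski's inequality gives $C_0\Lambda^2(\Lambda R)^{-20}[X]_p$. This proves (a) and (b).

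For (c), let $\varphi$ be Lipschitz on the scale $\Lambda$, as above. The decay of covariances gives $\mathrm{Var}\int\varphi X^\circ=\sigma^2\|\varphi\|_{L^2}^2+O(\Lambda^{-1})$. By \eqref{sum}, cutting off the slab $|t|\le\Lambda$ costs $O(\Lambda^{-1/2})$ in $L^2$. Outside that slab we may replace $X$ by $X^\circ1_{\mathcal D}$. This determines the variance of $\int\varphi X$.

Next discard the terms with $r>\Lambda^{1/4}$. Tile by cubes of side $\Lambda^{3/4}$, separated by corridors of width $2\Lambda^{1/4}$. By \eqref{sum}, the corridors contribute $O(\sqrt p\,\Lambda^{-1/4})$ in $L^p$. The cubes give independent variables $Z_i$ with $(\sum\|Z_i\|_{L^p}^4)^{1/4}\le C\sqrt p\,\Lambda^{-7/16}$. Now apply Lyapunov's theorem and Rosenthal's inequality in the form \cite{P94}
\[
\Big\|\sum Z_i\Big\|_{L^p}\le C_0\sqrt p\,\Big\|\sum Z_i\Big\|_{L^2}+C_0p\Big(\sum\|Z_i\|_{L^p}^p\Big)^{1/p}.
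\]
Resampling is handled as before, with a smooth cutoff in $|y-z|$.
\end{proof}

The lemma applies to $\sA^iX$, uniformly in $i\ge1$, with $\Lambda=\ell^i$ and $b=\Theta_i:=\theta*\theta_{1/\ell}*\dots*\theta_{\ell^{1-i}}$.

\subsection{The linearised step}
For neutral $B$ with $\|B\|_\infty\le\eps$, let $\cM_B:=\dd\cR(B)=\cL+\dd\cN(B)$. Fix $p$ and omit it from the notation. For a centred force $H$, put
\[
|H|_*:=\sg H+\inf\{\sg W:\pi_0H=\dv W\}.
\]
The next lemma shows that $\cM_B$ contracts everything except the part of $\pi_0H$ that is not a divergence. When $B$ and $H$ are stationary, so are all the fields $W$ constructed in its proof.

\begin{lemma}\label{l:lin}
Uniformly in $p$,
\begin{equation}\label{contract}
|\cM_BH|_*\le\tfrac12|H|_*,\qquad |(\cM_B-\cM_{B'})H|_*\le C\|B-B'\|_\infty\sg H .
\end{equation}
Consequently, for any product $\cM^{(m)}$ of $m$ such operators,
\begin{equation}\label{prod}
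\big|\cM^{(m)}H-\sA^m\pi_0H\big|_*\le2^{-m}\sg H+\sum_{i<m}2^{-(m-1-i)}\sg{\sA^i\pi_0H}\le C\sg H .
\end{equation}
\end{lemma}
\begin{proof}
Differentiating \eqref{zeta} at $v=0$ gives $\pi_0\dd\cN(B)H=\sA\,\dd B[0]\nabla(\Gamma*g)$, where $g$ solves $g=\pi_0H+\dd B[0]\nabla\Gamma*g$. Since $\dd B[0]$ commutes with spatial derivatives, this equals $\dv W$. The field $W$ is linear and exponentially local in $H$, is Lipschitz in $B$, and vanishes for $B=0$. Together with \eqref{N}, this proves the second bound in \eqref{contract}.

For the first, let $\pi_0H=\dv W$. Lemmas \ref{l:L} and \ref{l:avg}(a) give $\sg{\cL(H-\pi_0H)}\le C_0\ell^{-1}\sg H$, and this force has $\pi_0=0$. Also $\sA\dv W=\ell^{-1}\dv\sA W$ has $*$-norm at most $C_0\ell^{-1}\sg W$. Finally $|\dd\cN(B)H|_*\le C\eps\sg H$.

For \eqref{prod}, note that $|H-\pi_0H|_*\le\sg H$ and that $|\cM_BX-\sA X|_*\le\sg X$ for scalar $X$. Then iterate.
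\end{proof}

\section{Approximation steps and proof of the theorem}\label{s3}

In Section \ref{s:bounds} we define a truncated sequence of effective forces and bound it, assuming that the variance of the effective noise stays bounded. In Section \ref{s:sep} we show that the noise created at one scale is almost orthogonal to the noise from much smaller scales. This allows us to compute the flow in Section \ref{s:flow}, which also removes the assumption on the variance. In Section \ref{s:rec} we check that the truncation is inactive and recover $u$. Section \ref{s:final} concludes.

Throughout,
\[
K:=\min\{k:\ell^{2k}\ge NL\},\qquad n:=\lceil\log^2(1/\delta)\rceil,\qquad p_0:=2\lceil200L\rceil .
\]
Since $\delta^2L=4\pi\hb^2$, we can take $\hb$ so small that
\begin{equation}\label{small}
M\delta\sqrt{p_0}\le\eps/10,\qquad M^2\delta^2K\le\eps^2 .
\end{equation}

\subsection{Truncation and a priori bounds}\label{s:bounds}
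Let $\Gamma_0=G-G*\theta*\theta$ and $Z=\delta\nabla\Gamma_0*\xi$. Let $\hat Z$ be the pointwise radial projection of $Z$ on the unit disc. For $\|v\|_\infty<1$, solve
\begin{equation}\label{base}
y=\nabla\Gamma_0*f(\theta*v+\hat Z+y),\qquad\text{and put}\quad F_0[v]:=\theta*\big(f(\theta*v+\hat Z+y)+\delta\xi\big)-c_0 .
\end{equation}
Let $\hat F$ be the pointwise radial projection of a force $F$ on the ball of radius $\eps$ in $\BB$. This projection is $2$-Lipschitz. Define
\begin{equation}\label{rec}
F_{k+1}:=\cL F_k+\cN(\hat F_k)-c_{k+1},\qquad 0\le k<K .
\end{equation}
The deterministic functions of time $c_k$ are chosen so that $\xi_k:=\pi_0F_k$ is centred. Only the nonlinear term is truncated. We write $\bar F_k=\E F_k$ and $\tilde F_k=F_k-\bar F_k$.

With noise at all times, $F_k$ is stationary. We set
\[
\sigma_k^2:=(\xi_k|\xi_k),\qquad D_k:=I+\pi_2\bar F_k+(\pi_2\bar F_k)^{\mathsf T},\qquad Q_k:=\pi_3\bar F_k .
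\]
The same construction with $\xi^+=\xi1_{t>0}$ gives forces $F_k^+$. They depend only on the past, and $\xi_k^+$ vanishes for $t\le0$.

The laws of both sequences are invariant under spatial translations. Since $f$ and $\rho$ are even, they are also invariant under the reflection $v(t,x)\mapsto-v(t,-x)$. Hence $\bar F_k$ and $\bar F_k^+$ are neutral.

The proof of Lemma \ref{l:N} applies to \eqref{base}. There it works with weights of rate $10$ in place of $1$, because $f$ acts pointwise. So $F_0$ is an exponentially local Lipschitz function of the Gaussian fields $Z$ and $\delta\theta*\xi$. For $Z=0$ it has $\pi_2=0$ and $\pi_3=Q$. Also $[\xi_0-\delta\theta*\xi]_2=O(\delta^2)$, as $f$ vanishes to second order. Therefore
\begin{equation}\label{init}
\|\bar F_0\|_\infty\le C\eps^2,\quad \sg{F_0}_{p_0}\le C\delta,\quad (D_0,Q_0,\sigma_0^2/\delta^2)=(I,Q,1)+O(\delta).
\end{equation}
The first two bounds also hold for $F_0^+$.

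\begin{proposition}\label{p:bounds}
Let $k\le K$, and suppose that $\sigma_j^2\le2\delta^2$ for all $j<k$. Then for all $j\le k$, both sequences satisfy
\begin{equation}\label{apriori}
\|\bar F_j\|_\infty\le C\eps^2\le\eps/2,\qquad \sg{F_j}_{p_0}\le M\delta .
\end{equation}
Moreover, for $z=(t,x)$ with $t\ge0$,
\begin{equation}\label{half}
\Big\|\sup_{|y-z|\le1}\|(F_j^+-F_j)_y\|\Big\|_{L^2}\le C(1+t)^{-4}.
\end{equation}
\end{proposition}
\begin{proof}
We argue by induction and treat the two sequences together. Assume the conclusions for $j<k$. Put $\cM_j=\cM_{\bar F_j}$ and $\cM_{k,j}=\cM_{k-1}\cdots\cM_j$, and let
\[
\Sigma_j:=\cN(\hat F_j)-\cN(\bar F_j)-\dd\cN(\bar F_j)\tilde F_j,\qquad S_j:=\Sigma_j-\E\Sigma_j .
\]
Then
\begin{equation}\label{split}
\bar F_{j+1}=\cR\bar F_j+\E\Sigma_j-c_{j+1},\qquad \tilde F_{j+1}=\cM_j\tilde F_j+S_j .
\end{equation}
The force $\Sigma_j$ is the sum of a second order Taylor remainder in $\hat F_j-\bar F_j$ and of $\dd\cN(\bar F_j)(\hat F_j-F_j)$. The second term carries a factor $\eps$ by \eqref{N}, and $\hat F_j-F_j$ vanishes where $\|\tilde F_j\|\le\eps/2$. Both terms thus have local Lipschitz constant at most $C\min(\eps,\|\tilde F_j\|)$. It follows that
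\begin{equation}\label{S}
\|\E\Sigma_j\|_\infty\le CM^2\delta^2,\qquad [S_j]_q\le C\min\big(\eps[F_j]_q,\,[F_j]_{2q}^2\big).
\end{equation}

\emph{The mean.} By Lemma \ref{l:neutral} and \eqref{S}, the norm $\|\pi\bar F_j\|_\infty$ grows by at most $CM^2\delta^2$ per step. By \eqref{small} it stays below $C\eps^2$. The same lemma, with $B'=0$, then gives $\|\bar F_{j+1}\|_\infty\le C\eps^2+\frac12\|\bar F_j\|_\infty$. This proves the first bound in \eqref{apriori}.

\emph{The fluctuation.} Let $j=(k-n)_+$. By \eqref{split},
\begin{equation}\label{duhamel}
\tilde F_k=\cM_{k,j}\tilde F_j+\sum_{i=j}^{k-1}\cM_{k,i+1}S_i .
\end{equation}
Use the second bound for $[S_i]_q$ in \eqref{S} when $q\le p_0/2$, and the first otherwise. With \eqref{small}, this gives $[S_i]_q\le sq$ for all $q\le p_0$, where $s=C\eps M\delta/\sqrt{p_0}$. By Lemma \ref{l:avg}(b) and \eqref{prod},
\[
\sg{\cM_{k,i+1}S_i}_{p_0}\le Cs\big(1+(2/3)^{k-i}\sqrt{p_0}\big).
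\]
So the sum in \eqref{duhamel} contributes at most $Cs(n+\sqrt{p_0})\le C\eps M\delta\le M\delta/2$.

If $j=0$, the first term in \eqref{duhamel} contributes at most $C\delta$, by \eqref{init} and \eqref{prod}. Suppose $j>0$. For $i\ge n/2$, Lemma \ref{l:avg}(c) and \eqref{half} give
\[
\sg{\sA^i\xi_j}_{p_0}\le C(\sigma_j+p_0\ell^{-n/8})\le C\delta .
\]
For $i<n/2$ we have the bound $CM\delta$, and these terms enter \eqref{prod} with a weight of order $2^{-n/2}$. So the first term again contributes at most $C\delta$, with $C$ independent of $M$. Choosing $M\ge2C$ proves the second bound in \eqref{apriori}.

\emph{The boundary layer.} Let $d_j(t)$ be the supremum of the left side of \eqref{half} over times at least $t$. It is bounded by \eqref{apriori}, and $d_0$ decays exponentially. By \eqref{crude} and \eqref{N},
\[
d_k(t)\le C_0\ell^2d_{k-1}(\ell^2t/2)+Ce^{-t/C}.
\]
This reproduces \eqref{half} when $\ell$ is large.
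\end{proof}

\subsection{Scale separation}\label{s:sep}
In this subsection and the next we work with the stationary sequence, at levels where \eqref{apriori} holds. For a centred field, $O(s)$ means that $[\,\cdot\,]_p\le C_ps$ for each fixed $p$. The symbol $\tilde O$ allows in addition a power of $n$. By \eqref{apriori} and \eqref{S}, we have $\tilde F_k=O(\delta)$ and $S_k=O(\delta^2)$. The truncation error $\hat F_k-F_k$ is smaller than every power of $\delta$.

Let $q_k:=\pi_0S_k$ be the noise created at step $k$. By Lemma \ref{l:lin},
\begin{equation}\label{noise}
\xi_k=\sA^{k-j}\xi_j+\sum_{i=j}^{k-1}\sA^{k-1-i}q_i+\dv W,\qquad W=O\big(\delta+(k-j)\delta^2\big).
\end{equation}
This also holds for the sequence $F^+$. Since $\sA$ preserves $(\cdot|\cdot)$, we omit it inside this form. Then
\begin{equation}\label{var}
\sigma_k^2=\Big(\xi_j+\sum_{i=j}^{k-1}q_i\,\Big|\,\xi_j+\sum_{i=j}^{k-1}q_i\Big).
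\end{equation}
In particular $|\sigma_{k+1}^2-\sigma_k^2|\le C\delta^3$. This is too weak to be summed over $\delta^{-2}$ steps, and the following lemma supplies the missing cancellation.

\begin{lemma}\label{l:orth}
If $j\le k-n^3$, then $(\xi_j|q_k)=\tilde O(\delta^5)$.
\end{lemma}
\begin{proof}
By \eqref{N}, $q_k$ equals $P_2(\tilde F_k,\tilde F_k)+P_3(\tilde F_k,\tilde F_k,\tilde F_k)$ up to a constant and an error $O(\delta^4)$. Here $P_d=\pi_0\dd^d\cN(\bar F_k)/d!$. By Lemma \ref{l:lin}, for $j'\le m\le i$,
\begin{equation}\label{forget}
\tilde F_i=\cM_{i,m}\sA^{m-j'}\xi_{j'}+\sum_{i'=j'}^{i-1}\cM_{i,i'+1}S_{i'}+O(2^{-(i-m)}\delta).
\end{equation}
Apply this first with $i=k$, $m=k-n$ and $j'=k-n^2$. It gives $\tilde F_k=\cM_{k,k-n}X_1+E$, where $X_1=\sA^{n^2-n}\xi_{k-n^2}$. The error $E=\tilde O(\delta^2)$ is, up to negligible terms, a sum of images of the $S_i$ with $i\ge k-n^2$.

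Apply \eqref{forget} again with $m=k-n^2-n$ and $j'=k-n^3$. With $X_2=\sA^{m-j'}\xi_{j'}$, it gives $\tilde F_i=\cM_{i,m}X_2+\tilde O(\delta^2)$ for $k-n^2\le i\le k$. Substitute this in $P_3$, in the terms of $P_2$ that contain $E$, and in the quadratic part of each $S_i$. We obtain
\[
q_k=\Pi_1(X_1)+\Pi_2(X_2)+\tilde O(\delta^4),
\]
where $\Pi_1$ and $\Pi_2$ are polynomials of degree at most three. The error contributes $\tilde O(\delta^5)$ to $(\xi_j|q_k)$.

Both polynomials are unchanged when a constant is added to their argument. Indeed, each $\cM_i$ maps constants to constants, and the derivatives of $\cN$ vanish on constants by Lemma \ref{l:N}.

Let $(\Pi,X)$ be either pair, with $X=\sA^i\xi_{j'}$. Then $X=\theta*X^\flat$, where $X^\flat=\ell^2(\sA^{i-1}\xi_{j'})(\ell\,\cdot)$. Evaluating the multilinear terms of $\Pi$ on translates of $\theta$, and using \eqref{crude} and \eqref{N}, we can write
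\begin{equation}\label{kernel}
\Pi(X)(0)=\sum_{d\le3}\int w_d(y_1,\dots,y_d)X^\flat(y_1)\cdots X^\flat(y_d)\,\dd y .
\end{equation}
The kernels have $L^1$ norm at most $C^n$ for $\Pi_1$, and at most $C^{n^2}$ for $\Pi_2$.

Let $X'$ be the image of $\xi_j$ under the power of $\sA$ that brings it to the level of $X$. It remains to bound $\int\Cov(X'(y),\Pi(X)(0))\,\dd y$. Both $X'$ and $X^\flat$ are averages, over a scale ratio of order $\ell^i$, of fields with integrable cumulants. Their joint cumulants of orders three and four, integrated over $y$, are therefore $O(\ell^{-2i})$. As $i\ge n^2/2$ for $\Pi_1$ and $i\ge n^3/2$ for $\Pi_2$, these contributions are smaller than any power of $\delta$.

In the remaining terms, $X'$ is paired with one factor $X^\flat$. By stationarity they sum to
\[
(X'|X^\flat)\,\frac{\dd}{\dd c}\E\,\Pi(X+c)(0)\Big|_{c=0}=0 .\qedhere
\]
\end{proof}

\subsection{The flow of the coefficients}\label{s:flow}
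We write $Q(\kappa)=\kappa\cdot Q\kappa$ for quadratic forms, and put $a_k:=L\sigma_k^2/4\pi$.

\begin{proposition}\label{p:flow}
The bounds \eqref{apriori} and \eqref{half} hold for all levels up to $K$. With $s_k=2k\log\ell/L$, we have, uniformly in $k\le K$,
\[
Q_k=Q+o(1),\qquad D_k=D(s_k)+o(1),\qquad a_k=a(s_k)+o(1).
\]
\end{proposition}
\begin{proof}
Let $w=n^7$ and $\Lambda=\ell^w$. Consider a window of levels $[k,k+w]$ with $k\ge w^2$, and assume \eqref{apriori} up to level $k+w$. We compute the change of the coefficients across this window. Abbreviate $D_k,Q_k,\sigma_k$ by $D,Q,\sigma$ in Steps 1 and 2.

\smallskip
\emph{Step 1: reduction to an explicit model.}
By Lemma \ref{l:orth}, $(\xi_k|q_i)=\tilde O(\delta^5)$ for $i\ge k+n^3$. For $k\le i<k+n^3$, write $\xi_k$ in terms of $\xi_{k-n^3}$ by \eqref{noise}. The lemma then gives $(\xi_k|q_i)=O(n^3\delta^4)$. With $q=\sum_{i=k}^{k+w-1}q_i$, equation \eqref{var} becomes
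\begin{equation}\label{dsigma}
\sigma_{k+w}^2-\sigma_k^2=(q|q)+O(n^6\delta^4).
\end{equation}
By \eqref{split} and Lemma \ref{l:neutral}, we also have
\begin{equation}\label{dpi}
\pi\bar F_{k+w}-\pi\bar F_k=\sum_{i=k}^{k+w-1}\pi\,\E\,\tfrac12\dd^2\cN(\bar F_i)(\tilde F_i,\tilde F_i)+\tilde O(\delta^3).
\end{equation}
Define
\[
B_0[v]:=\pi_2\bar F_k:\nabla(\theta*v)+\tfrac12Q(\theta*v),\qquad B_i:=\cR^iB_0 .
\]
Since $\pi B_0=\pi\bar F_k$, Lemma \ref{l:neutral} gives $\|B_i\|_\infty\le C\eps^2$ and $\|B_i-\bar F_{k+i}\|_\infty\le C(2^{-i}+w\delta^2)$. Let
\[
X:=\sA^{w^2}\xi_{k-w^2},\qquad H_i:=\cM_{B_{i-1}}\cdots\cM_{B_0}X .
\]
By \eqref{duhamel} and Lemma \ref{l:lin}, $\tilde F_{k+i}=H_i+O((2/3)^i\delta)+\tilde O(\delta^2)$.

We may therefore replace $\frac12\dd^2\cN(\bar F_{k+i})(\tilde F_{k+i},\tilde F_{k+i})$ by $T_i:=\frac12\dd^2\cN(B_i)(H_i,H_i)$. The total error is $O(\delta^2)$, both in \eqref{dpi} and in $(q|q)^{1/2}$.

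The resulting expressions are polynomials in the moments of $X$ of order at most four. As in \eqref{kernel}, their kernels have norm at most $C^w$. Up to errors $O(\ell^{-w^2})$, the cumulants of $X$ are those of $\sigma_{k-w^2}\Theta_{w^2}*\dot W$. So we may take $X$ to be this Gaussian field. Note that $\sigma_{k-w^2}^2=\sigma^2+\tilde O(\delta^3)$.

Let $T$ be the term of order two in $X$ in the Taylor expansion of $\cR^w(B_0+X)$. By the chain rule, $T=\sum_i\cM_{B_{w-1}}\cdots\cM_{B_{i+1}}T_i$. Lemma \ref{l:lin} shows that $(\pi_0T|\pi_0T)=(\sum\pi_0T_i|\sum\pi_0T_i)$. Each $\E T_i$ is neutral up to a constant, so differentiating the conservation of $\pi$ in Lemma \ref{l:neutral} gives $\pi\E T=\sum\pi\E T_i$. It remains to compute $(\pi_0T|\pi_0T)$ and $\pi\E T$.

\smallskip
\emph{Step 2: the computation.}
Let $\nu=\theta_\ell*\dots*\theta_{\ell^w}$. Composing $w$ steps gives $\cR^w(B_0+X)[v]=\sA^wg$, where
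\[
g=B_0[\sU^wv+\zeta]+X,\qquad \zeta=\nabla(G-G*\nu*\nu)*g .
\]
Put $V=\theta*\sU^wv$ and $\psi=\theta*(G-G*\nu*\nu)*g$. Solving for the part that is linear in $\psi$, we find
\begin{equation}\label{psi}
\psi=\cG*\big(\pi_2B_0:\nabla V+\tfrac12Q(V+\nabla\psi)+X\big),\qquad
\hat\cG=\frac{m}{i\omega+\frac12|\kappa|^2+\frac12m\,(D-I)(\kappa)} .
\end{equation}
Here $(\omega,\kappa)$ are the Fourier variables and $m=\hat\theta(1-\hat\nu^2)$. As $|m|\le2$ and $|D-I|\le C\eps^2$, the denominator is comparable in modulus to $\varrho^2$, where $\varrho=|\omega|^{1/2}+|\kappa|$.

The function $\hat\cG$ is smooth and decays rapidly for $\varrho\ge1$. For $\varrho\le1/\Lambda$ it is $O(\Lambda^2)$, with $\kappa$-gradient $O(\Lambda^3)$. In the range between, it agrees with
\[
\gamma(\omega,\kappa):=\big(i\omega+\tfrac12D(\kappa)\big)^{-1}
\]
up to a relative error $O(\varrho+(\Lambda\varrho)^{-1})$, and the same holds for one $\kappa$-derivative.

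At $V=0$, the first order part of $\psi$ is $\psi_1=\cG*X$. It has spectral density $\cC=\sigma^2|\hat\Theta_{w^2}\hat\cG|^2$. Each integrand below is asymptotically homogeneous of degree $-4$ in $\varrho$. Up to a bounded error, we may therefore replace $\hat\cG$ by $\gamma$ and $\cC$ by $\sigma^2|\gamma|^2$, and integrate over $\omega\in\R$ and $\Lambda^{-1}\le|\kappa|\le1$. Periodicity is negligible, because $\Lambda=N^{o(1)}$. We use
\[
\int|\gamma|^2\gamma\,\frac{\dd\omega}{2\pi}=\frac1{D(\kappa)^2},\qquad
\int|\gamma|^2\gamma^2\,\frac{\dd\omega}{2\pi}=\frac1{D(\kappa)^3},\qquad
\int|\gamma|^4\,\frac{\dd\omega}{2\pi}=\frac2{D(\kappa)^3}.
\]

\emph{The noise.} Up to a divergence, the second order part of $g$ is $\frac12Q(\nabla\psi_1)$. By Wick's formula,
\begin{equation}\label{c1}
(\pi_0T|\pi_0T)=\frac12\int Q(\kappa)^2\cC^2\,\frac{\dd\omega\,\dd\kappa}{(2\pi)^3}=\sigma^4\int\frac{Q(\kappa)^2}{D(\kappa)^3}\,\frac{\dd\kappa}{(2\pi)^2}+O(\delta^4).
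\end{equation}

\emph{The nonlinearity.} For constant $V$, the symbol $\hat\cG$ is replaced by $\hat\cG/(1-i\hat\cG\,\kappa\cdot QV)$. For $\gamma$, this is a shift of $\omega$ by $-\kappa\cdot QV$. The matrix $\pi_3\E T$ is the Hessian in $V$ of $\frac12\E Q(\nabla\psi_1)$. Its homogeneous part is a multiple of $\partial_\omega^2|\gamma|^2$, whose integral in $\omega$ vanishes. Hence $\pi_3\E T=O(\delta^2)$.

\emph{The diffusivity.} Take $V=\nabla e^{i\bp\cdot x}$ and linearise in $V$. The coefficient of order $|\bp|^2$ in $\E g$ is minus the quadratic form of $\pi_2$. At order one in $X$, the response of $\psi$ is $\psi_1'=\cG*(\nabla\psi_1\cdot QV)$. At order two, the response of $\E g$ at $x=0$ is
\[
\E[\nabla\psi_1\cdot Q\nabla\psi_1']=-\int\cC\;\big(\kappa\cdot Q(\kappa+\bp)\big)(\kappa\cdot Q\bp)\,\hat\cG(\omega,\kappa+\bp)\,\frac{\dd\omega\,\dd\kappa}{(2\pi)^3}.
\]
Both formulas hold up to relative corrections $O(|\bp|^2)$. Expanding in $\bp$ and using $\nabla_\kappa\gamma=-\gamma^2D\kappa$, we get
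\begin{equation}\label{c2}
2\,\bp\cdot(\pi_2\E T)\bp=2\sigma^2\int\Big(\frac{(\kappa\cdot Q\bp)^2}{D(\kappa)^2}-\frac{Q(\kappa)(\kappa\cdot Q\bp)(\kappa\cdot D\bp)}{D(\kappa)^3}\Big)\frac{\dd\kappa}{(2\pi)^2}+O(\delta^2|\bp|^2).
\end{equation}

Now substitute $\kappa=rD^{-1/2}e$ with $|e|=1$. The radial integral gives a factor $\log\Lambda/(2\pi\sqrt{\det D})+O(1)$. The angular average of $e_ie_je_ke_l$ is $\frac18(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})$. Combining \eqref{dsigma}, \eqref{dpi}, \eqref{c1} and \eqref{c2}, we obtain
\begin{equation}\label{euler}
(D,a,Q)_{k+w}-(D,a,Q)_k=(s_{k+w}-s_k)\big((D',a',0)+o(1)\big).
\end{equation}
Here $D'$ and $a'$ denote the right sides of \eqref{wolf}, evaluated at $(D_k,a_k,Q_k)$.

\smallskip
\emph{Step 3: closing the induction.}
Suppose that $\sigma_j^2\le2\delta^2$ for all $j<k$. Then \eqref{apriori} holds up to level $k$. Apply \eqref{euler} on consecutive windows, and the one-step bound $C\delta^3$ on the $O(w^2)$ remaining steps. This gives $\sigma_k^2/\delta^2\le1+C\hb^2+o(1)$. The constant $C$ comes from \eqref{wolf} and is absolute, so $\sigma_k^2\le2\delta^2$. Thus the bounds hold up to level $K$. Finally, \eqref{euler} is an Euler scheme for \eqref{wolf}, with initial data given by \eqref{init}.
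\end{proof}

\subsection{Reconstruction of the solution}\label{s:rec}
Put $v_K=0$. For $k=K-1,\dots,0$, let $\zeta_k$ solve \eqref{zeta} with $F=\hat F_k^+$ and $v=v_{k+1}$, and set
\[
v_k:=\sU v_{k+1}+\zeta_k,\qquad g_k:=\hat F_k^+[v_k].
\]
Then $\|v_k\|_\infty\le\frac12$. Let $v_{-1}=\theta*v_0+\hat Z+y$ be given by \eqref{base} with noise $\xi^+$, and let $g_{-1}=f(v_{-1})+\delta\xi^+$. All these fields vanish for $t\le0$.

Let $\Omega_N$ be the event that no truncation is active, at any level, up to time $\ell^{2K}$ in the original units. By \eqref{apriori}, \eqref{small} and Markov's inequality, $F_k^+$ is truncated in a given unit cell with probability at most $5^{-p_0}$. A Gaussian tail bound handles $Z$. There are at most $N^4$ cells, so $\mathbb P(\Omega_N^c)\le N^{-100}$.

On $\Omega_N$, in this range of times, $\theta*g_{-1}-g_0$ and $\sA g_k-g_{k+1}$ are deterministic functions of time. Let $\nu_k=\theta*\theta_\ell*\dots*\theta_{\ell^k}$ and $\mu_k=\nu_k*\nu_k$, and write
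\[
G=\Gamma_0+\sum_{k=0}^{K-1}(\mu_k-\mu_{k+1})*G+\mu_K*G .
\]
The last kernel vanishes for $t\le\ell^{2K}$. Hence $u:=G*g_{-1}$ satisfies
\begin{equation}\label{decomp}
u=c_N(t)+\tilde u,\qquad \tilde u:=\sum_{k=-1}^{K-1}Y_k ,
\end{equation}
where $c_N$ is deterministic, $Y_{-1}$ is the centred version of $\Gamma_0*g_{-1}$, and $Y_k$ is that of $\nu_k*[(\Gamma*g_k)(\cdot/\ell^k)]$.

Taking gradients term by term gives $\nabla u=v_{-1}$. So on $\Omega_N$, the function $u$ is a mild solution of \eqref{kpz} up to time $NL$, with bounded continuous gradient. Such a solution is unique, which proves the first claim of Theorem \ref{main}.

In the same way, $U_k:=G*g_k$ satisfies $\nabla U_k=v_k$, and it equals $(\nu_k*u)(\ell^k\cdot)$ up to a deterministic function of time. As $\Omega_N^c$ is so unlikely, we may use these identities in $L^2$ with negligible error.

\begin{lemma}\label{l:Y}
For $k\ge0$, the variables $|v_k|_z$, $Y_k(z)$ and the first derivatives of $Y_k$ in level $k$ coordinates have $L^4$ norm at most $C\delta$. Let $O_j$ be the unit ball around $z$ in level $j$ coordinates. Resampling the noise outside $O_{k+m}$, or inside $O_{k-m}$ for $m\le k$, changes $Y_k(z)$ by at most $C2^{-m}\delta$ in $L^4$. The $L^4$ bound and the bound for resampling outside also hold for $Y_{-1}$.
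\end{lemma}
\begin{proof}
Consider two sequences of forces of norm at most $\eps$, and let $\triangle$ denote differences. From \eqref{zeta} and the bound $|\sU h|_{z,1}\le C_0\ell^{-1}|h|_{z/\ell,1}$, we get
\begin{equation}\label{lip}
|\triangle v_k|_{z,1}+|\triangle g_k|_{z,1}\le C\sum_{i\ge0}2^{-i}|\triangle\hat F_{k+i}^+|_{z/\ell^i}.
\end{equation}
For the sequence $\bar F_k^+$, all $v_k$ and $g_k$ vanish. Comparing with it gives the $L^4$ bounds. Resampling outside $O_{k+m}$ is handled by \eqref{lip} and \eqref{apriori}.

Now resample inside $O_j$. Let $e_i$ be the sum, over the unit cells at level $i$, of the $L^4$ norm of the supremum of $\|\triangle F_i^+\|$ on the cell. Then $e_j\le C\delta$ by \eqref{apriori}. One step divides volumes by $\ell^4$, so \eqref{crude} and \eqref{N} give
\[
e_{i+1}\le(C_0\ell^{-2}+C\eps)e_i\le e_i/2 .
\]
Insert this in \eqref{lip}. The claims for $Y_{-1}$ follow from \eqref{base}.
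\end{proof}

The lemma has three consequences. The first is
\begin{equation}\label{cov}
|\Cov(Y_k(z),Y_j(z))|\le C\delta^22^{-|k-j|/2}.
\end{equation}
The second is that the average of $Y_k$ against a test function at scale $\ell^{k+m}$ has $L^2$ norm $O(2^{-m/4}\delta)$. This holds for averages in space-time and for averages in space only. For the third, given a base point $z_0$ and a time scale $T$, put
\[
\tilde u(\varphi):=\int\varphi(z)\,\tilde u(z_0+\sqrt Tz)\,\dd z .
\]
Using the second consequence for the levels below $\sqrt T$, and the bound on derivatives for those above, we obtain
\begin{equation}\label{zero}
\|\tilde u(\varphi)\|_{L^2}\le C_\varphi\delta\qquad\text{whenever }\textstyle\int\varphi=0 .
\end{equation}
The constant depends on finitely many seminorms of $\varphi$.

\begin{proposition}\label{p:weak}
Suppose either that $T=N$, $s=1$, $z_0=0$ and $\mathcal D=\{t>0\}$, or that $\log T/L\to s\in(0,1)$, $z_0=(N,0)$ and $\mathcal D=\R^3$. For every test function $\psi$, the variable
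\[
\sqrt{L/4\pi}\;\tilde u\big(-\partial_t\psi-\tfrac12D(s):\nabla^2\psi\big)
\]
converges in law, together with its second moment, to $\mathrm N\big(0,a(s)\int_{\mathcal D}\psi^2\big)$.
\end{proposition}
\begin{proof}
Fix a large $m$, and choose $k$ such that $\Lambda:=\sqrt T/\ell^k$ lies in $[\ell^m,\ell^{m+1})$. Work at level $k$, with $\psi_\Lambda(z)=\Lambda^{-2}\psi((z-z_0/\ell^k)/\Lambda)$. All errors below are measured in $L^2$, after centring.

By \eqref{zero}, replacing $\tilde u$ by $\nu_k*\tilde u$ costs $O(\delta/\Lambda)$. So we may consider $U_k$, for which
\[
\int U_k\,(-\partial_t-\tfrac12\Delta)\psi_\Lambda=\int g_k\psi_\Lambda .
\]
By \eqref{multi}, \eqref{apriori} and Lemma \ref{l:Y},
\[
g_k=\xi_k^++\dd\bar F_k^+[0]v_k+O(\delta^2).
\]
The last term is negligible at fixed $m$.

The operator $\dd\bar F_k^+[0]$ is given by a vector measure with exponential tails. This measure is odd in $x$, by reflection symmetry. So the adjoint of this operator maps $\psi_\Lambda$ to a function of size $\Lambda^{-3}$, and replacing $\bar F_k^+$ by $\bar F_k$ costs $O(\delta/\Lambda)$, by \eqref{half}.

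Now expand $\psi_\Lambda$ by Taylor's formula. Only the terms that are odd in $x$ survive. The first of them gives $\pi_2\bar F_k$, and the remainder has size $\Lambda^{-5}$. Since $v_k=\nabla U_k$ is of order $\delta$,
\[
\int\psi_\Lambda\,\dd\bar F_k^+[0]v_k=\tfrac12\int U_k\,(D_k-I):\nabla^2\psi_\Lambda+O(\delta/\Lambda).
\]
By Proposition \ref{p:flow}, replacing $D_k$ by $D(s)$ costs $o(\delta)$.

Finally, by \eqref{noise} and Lemma \ref{l:avg}(a),
\[
\int\psi_\Lambda\,\xi_k^+=\int\psi_\Lambda\,\sA^n\xi_{k-n}^++O(\delta/\Lambda)+o(\delta).
\]
Lemma \ref{l:avg}(c) applies to the integral on the right, by \eqref{half}, and $L\sigma_{k-n}^2/4\pi\to a(s)$. Let $N\to\infty$ and then $m\to\infty$.
\end{proof}

\subsection{Final step}\label{s:final}
Let $G_D$ be the heat kernel of $\partial_t-\frac12D:\nabla^2$.

\begin{proof}[Proof of Theorem \ref{main}]
We start with \eqref{field}. Fix $t_1>0$ and $\varphi\in C_c^\infty(\R^2)$. Let $\alpha$ be a smooth probability density supported near $t_1$, and set
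\[
\psi(t,\cdot)=\int_t^\infty\alpha(t')\,G_{D(1)}(t'-t,\cdot)*\varphi\;\dd t' ,
\]
cut off smoothly in the region $t<0$, where $\tilde u$ vanishes. Proposition \ref{p:weak} shows that $\sqrt{L/4\pi}\,\tilde u(\alpha\otimes\varphi)$ converges to a centred Gaussian variable of variance $a(1)\int_{t>0}\psi^2$. This is the law of $\int H^{D(1),a(1)}\,\alpha\otimes\varphi$. The statement is linear in $\psi$, so the convergence is joint for finitely many test functions.

It remains to shrink $\alpha$ to a point. In \eqref{decomp}, the levels with $\ell^k\le\ell^{-m}\sqrt N$ contribute $O(2^{-m/4}\delta)$ to spatial averages. The levels with $\ell^{2k}\ge2t_1N$ vanish at the times considered. The other $O(m)$ levels are Lipschitz in the macroscopic time variable, with constant $C_m\delta$ in $L^2$, by Lemma \ref{l:Y}. Letting the support of $\alpha$ shrink and then $m\to\infty$ proves \eqref{field}.

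For \eqref{point}, take $z_0=(N,0)$, and consider a block of $m$ consecutive levels starting at $k$, where $s_k\to s\in(0,1)$. Write $D=D(s)$. Then
\[
\sum_{i=k}^{k+m-1}Y_i(z_0)=\big((\mu_k-\mu_{k+m})*\tilde u\big)(z_0).
\]
We have $\mu_k=\tau_k(t)G$ for a probability density $\tau_k$ on the time scale $\ell^{2k}$, whose rescaled shape converges as $k\to\infty$. By \eqref{zero} at the scales $\ell^k$ and $\ell^{k+m}$, replacing $G$ by $G_D$ in both kernels costs $O(\delta)$, uniformly in $m$. Moreover,
\[
(\tau_k-\tau_{k+m})G_D=(\partial_t-\tfrac12D:\nabla^2)(\chi G_D),\qquad \chi(t)=\int_0^t(\tau_k-\tau_{k+m}),
\]
and
\[
\int\chi^2G_D^2=\int\frac{\chi(t)^2\,\dd t}{4\pi t\sqrt{\det D}}=\frac{2m\log\ell}{4\pi\sqrt{\det D}}+O(1).
\]
By Proposition \ref{p:weak}, for fixed $m$ and large $N$, the block has variance
\[
(s_{k+m}-s_k)\frac{a(s)}{\sqrt{\det D(s)}}+O(\sqrt m\,\delta^2).
\]
By \eqref{cov}, covariances between different blocks contribute $O(\delta^2)$ per block. Sum over the $O(L/m)$ blocks, let $N\to\infty$ using dominated convergence, and then let $m\to\infty$. This shows that the variance of $\tilde u(z_0)$ converges to the integral in \eqref{point}.

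For asymptotic normality, let $m=\lceil10\log L\rceil$. Replace each $Y_k(z_0)$ by its conditional expectation given the noise in $O_{k+m}\setminus O_{k-m}$, with $O_j$ empty for $j<0$. By Lemma \ref{l:Y}, the total error tends to zero in $L^2$. The new sequence is $2m$-dependent.

Group it into blocks of length $\lceil L^{1/4}\rceil$, separated by gaps of length $2m$. By \eqref{cov}, the gaps have total variance $O(mL^{-1/4})$. The blocks are independent, and their fourth moments sum to $O\big(L^{3/4}(L^{1/4}\delta)^4\big)=O(L^{-1/4})$. Lyapunov's theorem gives \eqref{point}.
\end{proof}

\end{document}
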